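\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\WR}{\mathcal{WR}}
\newcommand{\sW}{\mathscr W}
\newcommand{\MM}{\mathbb M}
\newcommand{\FF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
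\newcommand{\C}{\mathbb C}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\EL}{\operatorname{EL}}
\renewcommand{\phi}{\varphi}

\title{W$^*$-superrigidity for Property (T) Groups with Arbitrary FC-center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a wreath-like product over a subgroup of a hyperbolic group acting faithfully with infinite orbits. We prove that every property (T) extension of $W$ with FC-central kernel is virtually W$^*$-superrigid. The nontrivial base group and the extension are arbitrary, both algebras may be twisted by any $2$-cocycles, and isomorphisms may be replaced by bifinite bimodules. This removes the splitting and commutativity hypotheses from the main theorem of Chifan, Fern\'andez Quero, Osin and Tan. It also solves their problem of finding such a group whose FC-center is locally finite and not virtually abelian. The conclusion fails for general abelian kernels.
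\end{abstract}

\maketitle

\section{Introduction}

\noindent The von Neumann algebra $\cL(G)$ of a countable group $G$ is generated by its left regular representation. For infinite $G$ it is a factor exactly when $G$ is \emph{ICC}, that is, when all nontrivial conjugacy classes are infinite. The group $G$ is \emph{W$^*$-superrigid} if $\cL(G)\cong\cL(H)$ forces $G\cong H$. Connes' Rigidity Conjecture \cite{Co82} predicted that all ICC groups with Kazhdan's property (T) are W$^*$-superrigid. Counterexamples were found in 2026 by OpenAI \cite{OAI1} and by Zhou \cite{Zh}, so the problem is now to determine which property (T) groups are remembered by their algebras.

The first W$^*$-superrigid groups were constructed by Ioana, Popa and Vaes \cite{IPV}. The first with property (T) are due to Chifan, Ioana, Osin and Sun \cite{CIOS}; they are wreath-like products with abelian base over hyperbolic groups. A recent preprint \cite{OAI2} treats ICC property (T) lattices. Groups with infinite center were studied in \cite{CFQT}, and W$^*$-superrigid examples were obtained by Donvil and Vaes \cite{DV2} and, with property (T), by Chifan, Fern\'andez Quero, Osin and Tan \cite{CFQOT}.

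The main theorem of \cite{CFQOT} gives virtual W$^*$-superrigidity for a property (T) extension of a wreath-like product under three restrictions: the kernel is central, the base group is free abelian, and the extension splits over the base. Together they provide a Cartan subalgebra in each fiber of $\cL(G)$ over its center, and the proof passes through orbit equivalence. The restrictions on the base and on the cocycle persist in the recent work \cite[Corollary D]{CN}.

In this paper we remove the last two restrictions and allow any kernel whose elements have finite conjugacy classes. The proof uses no Cartan subalgebra.

\section{Main results}

\noindent All groups are countable. The \emph{FC-center} $G^{fc}$ consists of the elements of $G$ with finite conjugacy class, and its subgroups are called \emph{FC-central}. We say that $G$ and $H$ are \emph{virtually isomorphic}, and write $G\cong_vH$, if $G_0/F_1\cong H_0/F_2$ for some finite index subgroups $G_0\leqslant G$, $H_0\leqslant H$ and finite normal subgroups $F_1\lhd G_0$, $F_2\lhd H_0$. (The definition in \cite{CFQOT} is slightly stricter. Remark \ref{strict} shows that it is satisfied for the groups considered there and for the group in Theorem C.) We call $G$ \emph{virtually W$^*$-superrigid} if $\cL(G)\cong\cL(H)$ implies $G\cong_vH$.

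Given an action $B\curvearrowright I$, the class $\WR(A,B\curvearrowright I)$ of \emph{wreath-like products} \cite{CIOS} consists of the extensions $1\to\bigoplus_{i\in I}A_i\to W\to B\to1$ in which $A_i\cong A$ and conjugation permutes the $A_i$ according to the given action. The subgroup $\bigoplus_iA_i$ is the \emph{base}.

\begin{defn}\label{class}
A group $G$ belongs to $\sW$ if it has property (T) and has an FC-central normal subgroup $F$ with $G/F\in\WR(A,B\curvearrowright I)$, where $A$ is any nontrivial group, $B$ is a subgroup of a hyperbolic group, $I\neq\emptyset$, and the action $B\curvearrowright I$ has infinite orbits and amenable kernel.
\end{defn}

The groups in \cite[Theorem 1.3]{CIOS} and \cite[Theorems A and F]{CFQOT} belong to $\sW$, since there $B$ is nonamenable and the stabilizers are amenable. A bimodule is \emph{bifinite} if it is finitely generated on each side. Our main result is the following.

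\begin{thmA}
Let $G\in\sW$, let $H$ be any group, and let $d$ and $c$ be any scalar $2$-cocycles on $G$ and $H$. If there is a nonzero bifinite $\cL_d(G)$-$\cL_c(H)$-bimodule $\cK$, then $G\cong_vH$. In particular, $G$ is virtually W$^*$-superrigid.

More precisely, there is a subgroup $\Sigma\leqslant G\times H$ such that
\begin{enumerate}
\item[(a)] $\Sigma$ projects onto finite index subgroups of $G$ and $H$, and $\Sigma\cap G$ and $\Sigma\cap H$ are finite;
\item[(b)] a nonzero finite dimensional subspace of $\cK$ is invariant under $\xi\mapsto u_g\xi v_h^*$ for all $(g,h)\in\Sigma$.
\end{enumerate}
\end{thmA}

Here $(u_g)$ and $(v_h)$ are the canonical unitaries. The theorem covers natural central extensions which do not split over the base; see Remark \ref{nonsplit}. For ICC groups it can be made precise.

\begin{thmB}
In Theorem A, assume that $G$ and $H$ are ICC. Then every irreducible bifinite $\cL_d(G)$-$\cL_c(H)$-bimodule is induced from a finite dimensional projective representation of the graph of an isomorphism between finite index subgroups of $G$ and $H$.

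If $\Psi\colon\cL_d(G)^t\to\cL_c(H)$ is a $*$-isomorphism, then $t=1$ and there are an isomorphism $\phi\colon G\to H$, a map $\eta\colon G\to\mathbb T$ and a unitary $w\in\cL_c(H)$ such that
$$\Psi(u_g)=\eta_g\,wv_{\phi(g)}w^*\quad\text{for all }g\in G.$$
In particular, $d$ is cohomologous to $c\circ\phi$, and every ICC group in $\sW$ is W$^*$-superrigid.
\end{thmB}

This extends \cite[Theorem 1.3]{CIOS}, where $A$ is abelian and there are no cocycles, and \cite[Theorem F]{CFQOT}, where $A$ is free abelian and $d$ is trivial on the base. Descriptions of bifinite bimodules with arbitrary cocycles were obtained for left-right wreath products in \cite{DV1} and for lattices in \cite{OAI2}. A further preprint of the authors of \cite{CIOS} on W$^*$- and C$^*$-superrigidity is cited in \cite{AMCFQ}. We have not seen it, and it may overlap with the untwisted case of Theorem B.

In \cite[Section 6.1]{CFQOT} the authors ask for a virtually W$^*$-superrigid property (T) group whose FC-center is locally finite and not virtually abelian. Theorem A and the next result provide one.

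\begin{thmC}
There is $G\in\sW$ such that $G^{fc}$ is locally finite and not virtually abelian, and every nontrivial element of $G^{fc}$ survives in a finite quotient of $G$.
\end{thmC}

One might hope to allow any amenable kernel $F$ in Definition \ref{class}. This is impossible, even for abelian kernels.

\begin{thmD}
There are an ICC group $W\in\WR(\Z,B\curvearrowright I)$ in $\sW$ and abelian groups $D_1,D_2$ with $W$-actions such that the groups $D_j\rtimes W$ are ICC, have property (T) and have isomorphic von Neumann algebras, but are not virtually isomorphic.
\end{thmD}

In particular, the virtual form of Connes' conjecture proposed in \cite[Section 6.1]{CFQOT} fails. The mechanism is the binary carry construction of \cite{OAI1}; our only contribution here is to adapt it to a wreath-like quotient.

We now describe the proof of Theorem A for $\cL(G)=\cL(H)$. This algebra is graded by $B$, and also by the quotient of $H$ by its amenable radical. The main new step shows that the two gradings commute, up to an intertwiner. As in \cite{CIOS}, we start by applying the Popa--Vaes dichotomy \cite{PV} to the comultiplication of \cite{IPV}. We then control the relative commutant of the base by an amenable invariant random subgroup of $H$. Once the gradings commute, property (T) can be played against a Bernoulli deformation of $G\times_BG$. This shows that $G$ has positive height with respect to $H$, in the sense of \cite{IPV}. The second new ingredient is Theorem \ref{height}, which deduces $G\cong_vH$ from positive height for \emph{every} property (T) group $G$. Unlike the criteria in \cite[Theorem 3.1]{IPV} and \cite[Theorem 4.1]{DV1}, it needs no weak mixing or centralizer assumption.

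\medskip
\noindent\textbf{Organization of the article.} Section \ref{groups} contains the group constructions and proves Theorems C and D. Section \ref{prelim} collects the von Neumann algebra tools. Section \ref{positive} establishes positive height, and Section \ref{rigidity} derives Theorems A and B.

\section{Extensions of wreath-like product groups}\label{groups}

\noindent We use three known results. First, $\EL_3(\mathcal S)$ has property (T) for every finitely generated unital ring $\mathcal S$ \cite{EJ}. Second, every property (T) group is a quotient of a torsion-free hyperbolic group with property (T) \cite{Cor}. The third is the following.

\begin{thm}[{\cite[Theorem 1.4]{CIOS}}]\label{dehn}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group, let $1\ne g\in\Gamma$, and let $N$ be the normal closure of $g^k$. For all large $k$, the group $B=\Gamma/N$ is ICC and hyperbolic, and $W=\Gamma/[N,N]\in\WR(\Z,B\curvearrowright I)$ for a transitive action with finite stabilizers.
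\end{thm}

The group $W$ is then ICC, and it belongs to $\sW$ if $\Gamma$ has property (T).

\begin{rem}\label{nonsplit}
In that case the central extension $\Gamma/[\Gamma,[N,N]]$ of $W$ also belongs to $\sW$. For large $k$ the group $N$ is free \cite[Theorem 5.1]{Sun}, so the center $[N,N]/[\Gamma,[N,N]]$ is the group of $B$-coinvariants of $\bigwedge^2\Z^{(I)}$. It is infinite, because it surjects onto the $\FF_2$-vector space spanned by the $B$-orbits of two-element subsets of $I$. Thus the preimage of the base is not abelian, and the extension does not split over the base.
\end{rem}

\subsection{Large FC-centers}
Property (T) groups whose FC-center is not virtually abelian were found by Ershov \cite{Er}; the use of elementary matrices for this purpose goes back to Kassabov (see \cite{Er}). We need an example compatible with Theorem \ref{dehn}.

\begin{proof}[\textbf{Proof of Theorem C}]
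Let $\mathcal S$ be the quotient of the free algebra $\FF_2\langle x,a\rangle$ by the span of all words which are not a block of consecutive letters in any of the words $w_n=ax^nax^nax^na$, $n\geq1$. Let $J$ be the ideal generated by $a$. A nonzero word with at least two letters $a$ contains $ax^na$ for exactly one $n$. Hence $J^2=\bigoplus_nJ_n$, where $J_n$ is the finite ideal generated by $ax^na$. The group $\Lambda=\EL_3(\mathcal S)$ has property (T). It is residually finite, since $\mathcal S$ is graded with finite components.

Let $V$ be the normal closure of $e_{12}(a)$ in $\Lambda$. Then $V\subset1+\MM_3(J)$, so $[V,V]\subset1+\MM_3(J^2)$. Thus $[V,V]$ is an increasing union of finite normal subgroups of $\Lambda$. The relations $[e_{ij}(y),e_{jl}(y')]=e_{il}(yy')$ show that $V$ contains all $e_{ij}(y)$ with $y\in J$. So $[V,V]$ contains $e_{12}(ax^na)$ and $e_{23}(x^nax^na)$. These lie in $1+\MM_3(J_n)$ and have commutator $e_{13}(w_n)\neq1$. Therefore $[V,V]$ contains an infinite direct sum of nonabelian groups, and is not virtually abelian.

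Choose an epimorphism $\phi\colon\Gamma\to\Lambda$ with $\Gamma$ torsion-free, hyperbolic and with property (T). Choose $g$ with $\phi(g)=e_{12}(a)$ and apply Theorem \ref{dehn} with $k$ odd. As $e_{12}(a)$ has order two, $\phi(N)=V$. Put $G=\Gamma/([N,N]\cap\ker\phi)$. The induced map $G\to\Lambda$ sends the kernel $F$ of $G\to W$ isomorphically onto $[V,V]$. Hence $F$ is FC-central and its nontrivial elements survive in finite quotients. Since $W$ is ICC, $G^{fc}=F$.
\end{proof}

\subsection{Abelian kernels}
The next proof follows \cite{OAI1}, including the use of Boolean polynomials to establish property (T), which also appears in \cite{Zh}.

\begin{proof}[\textbf{Proof of Theorem D}]
Let $\mathcal S$ be the ring of operators on $\FF_2^{(\Z)}$ generated by the shift, its inverse and the projection onto one coordinate. The group $\Lambda=\EL_3(\mathcal S)$ acts on $V=(\FF_2^{(\Z)})^3$. It contains all elementary transvections of the standard basis, so it is transitive on $V\setminus\{0\}$. Choose an epimorphism $\Gamma\to\Lambda$ as above. It is not injective, since $\Lambda$ has torsion. Theorem \ref{dehn}, applied to an element of its kernel, gives $W\in\sW$ which surjects onto $\Lambda$.

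Let $Q\subset V\otimes V$ be the span of the tensors $v\otimes v$, and let $X$ and $Y$ be the compact duals of $V$ and $Q$. The space $X\times Y$ carries the product group law and also the law
$$(x,y)+(x',y')=(x+x',\,y+y'+(x\otimes x')|_Q).$$
Both are abelian and $W$-invariant, and they have the same Haar measure. Let $D_1$ and $D_2$ be their duals. Then $\cL(D_1\rtimes W)\cong L^\infty(X\times Y)\rtimes W\cong\cL(D_2\rtimes W)$. Nonzero elements of $D_1=V\oplus Q$ have infinite orbits, so this algebra is a factor and both groups are ICC.

Fix $0\neq v_0\in V$ and let $O=\{(x,y):x(v_0)=y(v_0\otimes v_0)=0\}$, an open neighborhood of $0$. If $(x,y)\ne0$, then one of $v\mapsto x(v)$ and $v\mapsto y(v\otimes v)$ is a nonzero polynomial of degree at most two. Such a polynomial is nonzero on at least a quarter of every sufficiently large member of an exhaustion of $V$ by finite subspaces. Averaging over $v$ and using transitivity, we get
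$$1-m(O)\geq\tfrac14\big(1-m(\{0\})\big)$$
for every $W$-invariant probability measure $m$ on $X\times Y$. Suppose that a representation of $D_j\rtimes W$ has almost invariant unit vectors. By property (T) of $W$, we may take them $W$-invariant. Their spectral measures are then $W$-invariant and converge to the point mass at $0$, so eventually they have an atom at $0$. This gives a nonzero invariant vector. Hence $D_j\rtimes W$ has property (T).

Finally, $D_1$ has exponent two. The group $D_2$ has exponent four and $2D_2$ is infinite, because $2(x,y)=(0,x\otimes x)$ and $x\mapsto(x\otimes x)|_Q$ is injective. Finite index subgroups of $W$ have no nontrivial locally finite normal subgroups, since the base is torsion-free and $B$ is ICC and hyperbolic. So in a finite index subgroup of $D_j\rtimes W$, taken modulo a finite normal subgroup, the largest locally finite normal subgroup is a quotient of a finite index subgroup of $D_j$ by a finite group. It has exponent two for $j=1$ but not for $j=2$.
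\end{proof}

\section{Preliminaries on von Neumann algebras}\label{prelim}

\subsection{Twisted group von Neumann algebras}
For a normalized $2$-cocycle $\nu\colon\Lambda\times\Lambda\to\mathbb T$, the tracial von Neumann algebra $\cL_\nu(\Lambda)$ is generated by unitaries with $u_ku_l=\nu(k,l)u_{kl}$ and $\tau(u_k)=0$ for $k\neq1$. We write $\lambda_k$ for these unitaries when $\nu=1$. For $S\lhd\Lambda$, we denote by
$$\delta_S\colon\cL_\nu(\Lambda)\to\cL_\nu(\Lambda)\ot\cL(\Lambda/S),\qquad\delta_S(u_k)=u_k\otimes\lambda_{kS},$$
the usual coaction. The use of such untwisted coactions to handle cocycles comes from \cite{DV1}.

Throughout, $P$ is a tracial von Neumann algebra, and $\MM(P)$ denotes the matrices over $P$ of some finite size, with the non-normalized trace. Homomorphisms are normal $*$-homomorphisms, possibly non-unital. They are applied entrywise to matrices and act as the identity on additional tensor factors, whose order we ignore. A \emph{representation of $\Gamma$ in $P$} is a map $\sigma$ from $\Gamma$ to the unitary group of a nonzero corner $p\MM(P)p$ which is multiplicative up to scalars and has $\sigma(1)=p$. A homomorphism $\theta$ of $\cL_\nu(\Gamma)$ is identified with the representation $g\mapsto\theta(u_g)$.

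For $x\in\MM(P\ot\cL_\nu(\Lambda))$ and $X\subset\Lambda$, let $x_X$ be the part of the Fourier series of $x$ supported on $X$, and put $\|x\|_X=\|x_X\|_2$. Given $a,b$ and $\e>0$, approximation by finite Fourier sums gives a finite set $E\subset\Lambda$ and $C>0$ such that
\begin{equation}\label{approx}
\|axb\|_X\leq\e+C\|x\|_{EXE}\quad\text{for all }X\subset\Lambda\text{ and }\|x\|\leq1.
\end{equation}

\subsection{Intertwining techniques}
An \emph{intertwiner} of two representations $\sigma_1,\sigma_2$ in $P$ is a matrix $T=\sigma_1(1)T\sigma_2(1)$ over $P$ with $\sigma_1(g)T=T\sigma_2(g)$ for all $g$. We write $\sigma_1\sim\sigma_2$ if there is a nonzero intertwiner. This relation is symmetric; we never use it transitively.

\begin{thm}[{\cite[Theorem 2.1, Corollary 2.3]{Po}}]\label{popa}
Let $\sigma$ be a representation of $\Gamma$ in $P\ot\cL_\nu(\Lambda)$ and let $S\leqslant\Lambda$. The following are equivalent.
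\begin{enumerate}
\item $\inf_g\|\sigma(g)\|_{ESE}>0$ for some finite set $E\subset\Lambda$.
\item $\sigma\sim\theta\sigma$ for some homomorphism $\theta\colon\sigma(\Gamma)''\to\MM(P\ot\cL_\nu(S))$.
\item The basic construction over $\MM(P\ot\cL_\nu(S))$ contains a nonzero projection of finite trace which lies under $\sigma(1)$ and commutes with $\sigma(\Gamma)$.
\end{enumerate}
\end{thm}

We then write $\sigma\prec S$. This is Popa's relation $\sigma(\Gamma)''\prec P\ot\cL_\nu(S)$. Note that $\mathrm{id}_{\cL_\nu(\Lambda)}\prec S$ only if $S$ has finite index, by Neumann's lemma on coverings by cosets.

\begin{rem}\label{trans}
If $T$ is a nonzero intertwiner in (2), we may cut $\sigma'=\theta\sigma$ so that $\sigma'(1)$ is the support of $(T^*T)_S$. Then $TT'\ne0$ for every nonzero matrix $T'=\sigma'(1)T'$ over $P\ot\cL_\nu(S)$. Hence $\sigma'\prec S'$ implies $\sigma\prec S'$ for all $S'\leqslant S$.
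\end{rem}

\begin{lem}\label{degree}
Let $\sigma$ be a representation of $\Gamma$ in $P\ot\cL_\nu(\Lambda)$, let $S\lhd\Lambda$, and let $\phi\colon\Gamma\to\Lambda/S$ be a homomorphism. Then $\delta_S\sigma\sim\sigma\otimes\lambda_\phi$ if and only if $\inf_g\|\sigma(g)\|_{E\phi(g)E}>0$ for some finite set $E\subset\Lambda$.
\end{lem}

\begin{proof}
For $a,b\in\Lambda/S$ we have
$$\|\sigma(g)\|_{a\phi(g)b}^2=\big\langle\delta_S\sigma(g)\,(1\otimes\lambda_b^*)\,(\sigma(g)\otimes\lambda_{\phi(g)})^*,\,1\otimes\lambda_a\big\rangle.$$
These are coefficients of the unitary representation $\xi\mapsto\delta_S\sigma(g)\xi(\sigma(g)\otimes\lambda_{\phi(g)})^*$. If a finite sum of them is bounded below, then the element of minimal norm in the closed convex hull of a suitable orbit is a nonzero intertwiner. Conversely, let $T\neq0$ be an intertwiner. The Fourier coefficient of $T^*\delta_S\sigma(g)T=T^*T(\sigma(g)\otimes\lambda_{\phi(g)})$ at $\phi(g)\in\Lambda/S$ has constant nonzero $2$-norm. Now apply \eqref{approx} in the group $\Lambda/S$.
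\end{proof}

\begin{lem}\label{double}
Let $\Lambda_1,\Lambda_2\leqslant\Lambda$ and let $\sigma_j$ be a representation of $\Gamma$ in $P\ot\cL_\nu(\Lambda_j)$, for $j=1,2$. Let $T$ be an intertwiner over $P\ot\cL_\nu(\Lambda)$. If $\|T\|_{\Lambda_1x\Lambda_2}\neq0$, then $\sigma_1\prec\Lambda_1\cap x\Lambda_2x^{-1}$.
\end{lem}

\begin{proof}
Put $S=\Lambda_1\cap x\Lambda_2x^{-1}$ and $T_0=T_{\Lambda_1x\Lambda_2}$. Then $\langle\sigma_1(g)T_0,T_0\sigma_2(g)\rangle=\|T_0\|_2^2$ for all $g$. For $y,y'\in\Lambda_1x\Lambda_2$ and matrices $a,a'$ over $P$,
$$|\langle\sigma_1(g)(a\otimes u_y),(a'\otimes u_{y'})\sigma_2(g)\rangle|\leq C\|\sigma_1(g)\|_{\Lambda_1\cap y'\Lambda_2y^{-1}},$$
and $\Lambda_1\cap y'\Lambda_2y^{-1}$ is a two-sided translate of $S$. Approximating $T_0$ by finite sums gives condition (1) of Theorem \ref{popa}.
\end{proof}

\subsection{Relative amenability}
Let $\cP=P\ot\cL(B)$. A subalgebra $Q\subset p\cP p$ is \emph{amenable relative to $P$} if the trace of $p\cP p$ extends to a $Q$-central positive functional on $p\langle\cP,e_P\rangle p$ \cite{OP}. There is a largest projection $z(Q)\in Q'\cap p\cP p$ such that $Qz(Q)$ is amenable relative to $P$. It commutes with the normalizer of $Q$, and it is nonzero if $Q\prec P$ \cite[Lemmas 2.4 and 2.6]{DHI}. If $Q$ is generated by a representation of a property (T) group, then conversely $z(Q)\neq0$ implies $Q\prec P$, since almost central vectors in $L^2\langle\cP,e_P\rangle$ yield a central one.

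\begin{thm}[{\cite[Theorem 1.4]{PV}, \cite[Lemma 5.2]{KV}}]\label{pv}
Let $B$ be a subgroup of a hyperbolic group and let $Q\subset p\cP p$ satisfy $Q\not\prec P$. Then $Q'\cap p\cP p$ is amenable relative to $P$. If $Q$ is amenable relative to $P$, then so is the algebra generated by its normalizer.
\end{thm}

\subsection{Bifinite bimodules}\label{bim}
Let $\cM=\cL_d(G)$ and $\cN=\cL_c(H)$, and let $\cK$ be a nonzero bifinite $\cM$-$\cN$-bimodule. Choose right bounded vectors $\xi_1,\dots,\xi_n$ and left bounded vectors $\zeta_1,\dots,\zeta_m$ such that
$$\xi=\sum_i\xi_i\langle\xi_i,\xi\rangle_\cN=\sum_k{}_\cM\langle\xi,\zeta_k\rangle\zeta_k\quad\text{for all }\xi\in\cK.$$
The functional $x\mapsto\sum_i\langle x\xi_i,\xi_i\rangle$ is a normal trace on $\cM$. After cutting $\cK$ by a central projection of $\cM$, we may assume that its density is bounded. Then the $\xi_i$, and hence all right bounded vectors, are left bounded. After a similar cut on the other side, the two notions of boundedness agree. We always pass to such a nonzero sub-bimodule.

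Define homomorphisms $\alpha\colon\cM\to\MM_n(\cN)$ and $\beta\colon\cN\to\MM_m(\cM)$ by
$$\alpha(x)_{ij}=\langle\xi_i,x\xi_j\rangle_\cN,\qquad\beta(y)_{kl}={}_\cM\langle\zeta_ky,\zeta_l\rangle.$$
If $w_i$ is the row $({}_\cM\langle\xi_i,\zeta_k\rangle)_k$, then
\begin{equation}\label{coef}
\tau(y^*\alpha(x)_{ij})=\langle x\xi_j,\xi_iy\rangle=\langle xw_j,w_i\beta(y)\rangle,\qquad\tau(x^*\beta(y)_{kl})=\langle\zeta_ky,x\zeta_l\rangle.
\end{equation}
Consider the columns $\ba=({}_\cM\langle\zeta_k,\xi_i\rangle)_{(i,k)}$ and $\bb=(\langle\xi_i,\zeta_k\rangle_\cN)_{(k,i)}$. The two expansions of $\xi$ give the conjugate equations
\begin{equation}\label{conj}
\beta\alpha(x)\ba=\ba x,\qquad\alpha\beta(y)\bb=\bb y,\qquad\alpha(\ba)^*\bb=\alpha(1),\qquad\beta(\bb)^*\ba=\beta(1).
\end{equation}
Here and below, a matrix is repeated diagonally when the sizes require it. We record Frobenius reciprocity in the form we need.

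\begin{lem}\label{frob}
The following hold whenever the compositions are defined, and also with $\alpha$ and $\beta$ interchanged.
\begin{enumerate}
\item[(a)] If $\alpha\theta_1\sim\theta_2$, then $\theta_1\sim\beta\theta_2$.
\item[(b)] If $\theta_1\alpha\sim\theta_2$, then $\theta_1\sim\theta_2\beta$.
\item[(c)] If $\theta\alpha\prec S$, then $\theta\prec S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T\ne0$ be the given intertwiner. For (a), $T'=\ba^*\beta(T)$ is an intertwiner, and $\alpha(T')\bb=T$ by \eqref{conj}. For (b), $T'=\theta_1(\bb)^*T$ is an intertwiner, and $T'\theta_2(\ba)=T$. Part (c) follows from (b) and Theorem \ref{popa}(2).
\end{proof}

\section{Positive height}\label{positive}

\noindent Fix $G\in\sW$, with $F$, $A$, $B$ and $I$ as in Definition \ref{class}. Let $R\lhd G$ be the preimage of the base, so that $G/R=B$ and $K:=R/F=\bigoplus_iA_i$. Let $G_i$ be the stabilizer of $i\in I$ in $G$. The subgroups $R$ and $G_i$ have infinite index. Fix $H$, $d$, $c$ and $\cK$ as in Theorem A, and keep the notation of Section \ref{bim}. The goal of this section is the following result.

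\begin{thm}\label{posheight}
We have $\inf_{g\in G}\max_{h\in H}\|\alpha(u_g)\|_{\{h\}}>0$.
\end{thm}

We start with a rigidity statement for representations which respect the grading by $B$. It plays the role that cocycle superrigidity has in \cite{CIOS}. Its first step is Popa's malleability argument \cite{Po}, with Ioana's free product deformation \cite{Io}.

\begin{prop}\label{bernoulli}
Let $\sigma$ be a representation of $G$ in $P\ot\cM$. If $\inf_g\|\sigma(g)\|_{EgRE}>0$ for some finite set $E\subset G$, then $\inf_g\|\sigma(g)\|_{E'gE'}>0$ for some finite set $E'\subset G$.
\end{prop}

\begin{proof}
Identify $R\rtimes G$ with $\{(rg,g):r\in R,\ g\in G\}\leqslant G\times G$, so that $G$ is the diagonal. Put $\sigma_1(g)=\sigma(g)\otimes\lambda_g$. The hypothesis gives $\sigma_1\prec R\rtimes G$, and it suffices to prove $\sigma_1\prec G$. The second coordinate shows that $\sigma_1\not\prec R\rtimes G_i$ for all $i$. By Remark \ref{trans}, we may replace $\sigma_1$ by a representation in $P\ot\cL_\nu(R\rtimes G)$ with the same property, where $\nu$ is the restricted cocycle.

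\smallskip
\emph{Step 1: $\sigma_1\prec F\rtimes G$.} Let $\Lambda=(R\rtimes G)/F=K\rtimes G$. We view $\sigma_2=\delta_F\sigma_1$ as a representation in $\cP=P_1\ot\cL(\Lambda)$, where $P_1=P\ot\cL_\nu(R\rtimes G)$. Then $\sigma_2\not\prec K\rtimes G_i$ for all $i$, and we must show that $\sigma_2\prec G$.

Let $\widetilde K=\bigoplus_i(A_i*\langle z_i\rangle)$, with $z_i$ of infinite order. Extend the action of $G$ on $K$ by $g\cdot z_i=z_{gi}$, and put $\widetilde\cP=P_1\ot\cL(\widetilde K\rtimes G)$. Define $z_i^t$ using the principal argument. The automorphisms $\theta_t=\bigotimes_i\Ad(z_i^t)$ commute with $G$, so they extend to a continuous flow on $\widetilde\cP$ which fixes $P_1\ot\cL(G)$. The automorphism $\kappa\colon z_i\mapsto z_i^{-1}$ fixes $\cP$ and satisfies $\kappa\theta_t=\theta_{-t}\kappa$. Also $\theta_1(\cP)=P_1\ot\cL(\Lambda')$, where $\Lambda'=(\bigoplus_iz_iA_iz_i^{-1})\rtimes G$.

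Let $\Lambda''=(\bigoplus_iA_i'')\rtimes G$ be either $\Lambda$ or $\Lambda'$. Every double coset other than $\Lambda\Lambda''$ contains an element $x\in\widetilde K$ for which the finite set $J=\{i:x_i\notin A_iA_i''\}$ is nonempty. The group $\Lambda\cap x\Lambda''x^{-1}$ preserves $J$, so it has a finite index subgroup inside some $K\rtimes G_i$. Lemma \ref{double} now has two consequences:
\begin{enumerate}
\item[(i)] every self-intertwiner of $\sigma_2$ over $\widetilde\cP$ has entries in $\cP$;
\item[(ii)] if $\sigma_2\sim\theta_1\sigma_2$, then $\sigma_2\prec\Lambda\cap\Lambda'=G$.
\end{enumerate}

Apply property (T) to the unitary representation $\xi\mapsto\sigma_2(g)\xi\theta_t(\sigma_2(g))^*$. For $t=2^{-j}$ small enough, we get a nonzero partial isometry $T$ which intertwines $\sigma_2$ and $\theta_t\sigma_2$. By (i), $\kappa$ fixes $TT^*$. So $\theta_t(\kappa(T)^*T)$ is a nonzero partial isometry, and it intertwines $\sigma_2$ and $\theta_{2t}\sigma_2$. After $j$ such doublings, (ii) applies.

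\smallskip
\emph{Step 2: $\sigma_1\prec G$.} By Step 1 and Remark \ref{trans}, we may assume that $\sigma_1$ is a representation in $P\ot\cL_\nu(F\rtimes G)$. Every finite subset of $F$ lies in a finitely generated normal subgroup $F_0\leqslant F$ of $G$ whose centralizer has finite index. Thus $F_0$ is virtually abelian and $G$ acts on it through a finite group. Averaging indicators of F\o lner sets over this finite group gives finitely supported unit vectors $\eta_j\in\ell^2F$ which are invariant under conjugation by $G$ and almost invariant under translation by $F$.

The functions $\chi_j(f,g)=\langle\lambda_f\eta_j,\eta_j\rangle$ on $F\rtimes G$ are positive definite and converge to $1$ pointwise. Each is supported on $E_jG$ for a finite set $E_j\subset F$. Let $m_j$ be the completely positive Fourier multiplier with symbol $\chi_j$. The functions
$$g\longmapsto\tau\big(\sigma_1(g)^*m_j(\sigma_1(g))\big)=\sum_x\chi_j(x)\|\sigma_1(g)\|_{\{x\}}^2$$
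are positive definite on $G$ and converge pointwise to $\tau(\sigma_1(1))$. By property (T) they converge uniformly. So $\inf_g\|\sigma_1(g)\|_{E_jG}>0$ for large $j$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{posheight}}]
Let $R_H$ be the amenable radical of $H$. We use the three coactions
$$\delta=\delta_R\colon\cM\to\cM\ot\cL(B),\qquad\gamma=\delta_{R_H}\colon\cN\to\cN\ot\cL(H/R_H),\qquad\Delta=\delta_{\{1\}}\colon\cN\to\cN\ot\cL(H).$$
In compositions, each map acts on the tensor factor $\cM$ or $\cN$. Lemma \ref{frob}(c) and the equality $\|\beta\Delta(v_h)\|_X=\|\beta(v_h)\|_X$ for $X\subset G$ give
\begin{equation}\label{nondeg}
\beta\not\prec R,\qquad\beta\alpha\not\prec R,\qquad\beta\Delta\alpha\not\prec R.
\end{equation}

\begin{claim}\label{locate}
\emph{(a)} The restriction of $\beta\Delta\alpha$ to the group $R$ satisfies $\beta\Delta\alpha|_R\prec R$.

\emph{(b)} For every $\e>0$ there is a finite set $E\subset G$ such that $\|\beta(a)\|_{G\setminus ER}\leq\e$ for all $a$ in the unit ball of $\cL_c(R_H)$.
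\end{claim}

\begin{proof}[Proof of Claim \ref{locate}]
(a) View $\Theta=\delta\beta\Delta\alpha$ as a homomorphism into $\cP=P\ot\cL(B)$, and put $p=\Theta(1)$. We have $\tau(p)=\tau(\alpha(1))\tau(\beta(1))>0$. By \eqref{nondeg}, $\Theta(\cM)\not\prec P$, so property (T) gives $z(\Theta(\cM))=0$. It suffices to show that $Q=\Theta(\cL_d(R))$ has $z(Q)\neq0$. Indeed, $\Theta(G)$ normalizes $Q$, so Theorem \ref{pv} then gives $Qz(Q)\prec P$, which proves (a).

For $T\leqslant R$, let $\mathscr C_T$ be the set of positive functionals $\psi$ on $p\langle\cP,e_P\rangle p$ which are invariant under $\Ad\Theta(T)$, are dominated by $\tau$ on $p\cP p$, and satisfy $\psi(p)\geq\tau(p)/2$. This set is convex and weak$^*$ compact. If $\psi\in\mathscr C_R$, then $\psi$ is $Q$-central and its density on $p\cP p$ commutes with $Q$; cutting by a spectral projection of the density shows that $z(Q)\ne0$. By compactness, it is therefore enough to prove that $\mathscr C_T\neq\emptyset$ when $T$ is finitely generated.

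The image of such a $T$ in $K$ is supported on a finite set $J\subset I$. As the orbits are infinite, there is $g\in G$ with $gJ\cap J=\emptyset$. The commutators of generators of $T$ with generators of $gTg^{-1}$ lie in $F$. Let $F_0$ be their normal closure in $G$. The centralizer $G_0$ of $F_0$ is normal of finite index. Put
$$T_0=T\cap G_0,\qquad T_1=[T_0,T_0],\qquad T_2=[T_1,T_1].$$
For $t'\in gT_0g^{-1}$, the map $t\mapsto[t,t']$ is a homomorphism from $T_0$ to the center of $G_0$. So $t'$ commutes with $T_1$. Then $t\mapsto[u_t,u_{t'}]$ is a character of $T_1$, and it is trivial on $T_2$. Hence $Q_1=\Theta(\cL_d(T_2))$ commutes with its conjugate $Q_2=\Theta(\cL_d(gT_2g^{-1}))$.

The projections $z(Q_1)$ and $z(Q_2)$ have equal trace, and they commute with each other and with $Q_1$ and $Q_2$. If $q=(p-z(Q_1))(p-z(Q_2))$ were nonzero, Theorem \ref{pv} would give that $Q_1q\prec P$ or that $Q_2q$ is amenable relative to $P$. Both contradict maximality. Thus $\tau(z(Q_1))\geq\tau(p)/2$, and $\mathscr C_{T_2}\neq\emptyset$. The amenable group $T/T_2$ has a fixed point in $\mathscr C_{T_2}$, so $\mathscr C_T\ne\emptyset$.

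(b) Now view $\delta\beta$ as a homomorphism into $P\ot\cL(B)$, and let $Q=\delta\beta(\cL_c(R_H))$. This algebra is amenable and normalized by $\delta\beta(H)$. Suppose that $Qq\not\prec P$ for some nonzero projection $q\leq\delta\beta(1)$ commuting with $\delta\beta(\cN)$, and put $\theta=\delta\beta(\cdot)q$. By Theorem \ref{pv}, $\theta(\cN)$ is amenable relative to $P$. Since $\delta\beta\sim\theta$, Lemma \ref{frob}(b) shows that $\theta\alpha\neq0$. Property (T) gives $\theta\alpha(\cM)\prec P$, and so $\beta\alpha\prec R$, contrary to \eqref{nondeg}. By \cite[Lemma 2.4]{DHI}, it follows that $Qq\prec P$ for every nonzero projection $q$ in the relative commutant of $Q$. By \cite[Lemma 2.5]{Va13}, this means that the unit ball of $Q$ is approximated, uniformly in $\|\cdot\|_2$, by elements supported on a finite subset of $B$. This is (b).
\end{proof}

\begin{claim}\label{centralizer}
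If $S\leqslant H$ and $\alpha|_R\prec S$, then the centralizer $C=C_H(S)$ is amenable.
\end{claim}

\begin{proof}[Proof of Claim \ref{centralizer}]
The algebra $\cL_d(R)'\cap\cM$ is contained in $\cL_d(V)$, where $V$ is the group of elements with finite $R$-conjugacy class. The group $V\cap R=R^{fc}$ is amenable. If $g$ moves $i$ and $r\in R$ lifts a nontrivial element of $A_i$, then the image of $[r,g]$ in $K$ has support $\{i,gi\}$. So each element of $V$ moves only finitely many points of $I$. Hence the image of $V$ in $B$ is locally finite modulo the kernel of the action, and $V$ is amenable. Thus $Q_0=\alpha(\cL_d(R)'\cap\cM)$ is amenable.

Let $Q$ be the relative commutant of $\alpha(\cL_d(R))$ in $\alpha(1)\MM_n(\cN)\alpha(1)$. By \eqref{conj}, the map $\Phi(x)=\alpha(\ba^*\beta(x)\ba)$ is completely positive and $Q_0$-bimodular from $Q$ to $Q_0$. For $x\geq0$ we have $\bb x\bb^*\leq\|\bb\|^2\alpha\beta(x)$. Compressing by $\alpha(\ba)$ gives $x\leq\|\bb\|^2\Phi(x)$, at every matrix level. So $Q_0\subset Q$ has finite Pimsner--Popa index, and $Q$ is amenable.

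Passing to relative commutants in $\alpha|_R\prec S$ gives $\cL_c(S)'\cap\cN\prec Q$ \cite[Lemma 3.5]{Va08}. For $s\in S$, the map $k\mapsto[v_k,v_s]$ is a character of $C$, so $\cL_c([C,C])\subset\cL_c(S)'\cap\cN$. Therefore $\cL_c([C,C])$ has an amenable direct summand. It follows that $[C,C]$, and hence $C$, is amenable.
\end{proof}

The next claim uses the theorem of Bader, Duchesne and L\'ecureux \cite{BDL}: a random amenable subgroup whose law is invariant under conjugation lies almost surely in the amenable radical. See \cite{AHO} for a von Neumann algebraic form of that theorem.

\begin{claim}\label{irs}
If $s\in H$ and $\alpha|_R\prec C_H(s)$, then $s\in R_H$.
\end{claim}

\begin{proof}[Proof of Claim \ref{irs}]
Identify $\cK$ with $\alpha(1)(\C^n\otimes\ell^2H)$. For $X\subset H$, let $\Pi(X)$ be the compression to $\cK$ of the projection onto $\C^n\otimes\ell^2X$. For $S\leqslant H$, let $\mathcal C_S$ be the commutant of the right action of $\cL_c(S)$ on $\cK$, with its canonical semifinite trace $\Tr$. Let $z_S$ be the supremum of the projections of finite trace in $\mathcal C_S$ which commute with $\cL_d(R)$. By Theorem \ref{popa}, $z_S\neq0$ if and only if $\alpha|_R\prec S$.

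Since $R$ is normal, $z_S$ commutes with $\cM$. Let $t$ be the normal state on $\mathbb B(\cK)$ proportional to $x\mapsto\sum_k\langle x\zeta_k,\zeta_k\rangle$. It is a faithful trace on the commutant of $\cM$. Right multiplication by $v_h^*$ belongs to this commutant and carries $z_S$ to $z_{hSh^{-1}}$. Thus
\begin{equation}\label{invariance}
t(z_{hSh^{-1}})=t(z_S)\quad\text{for all }h\in H.
\end{equation}

Fix a symmetric probability measure $\mu$ on $R$ with full support. For $x\in\mathbb B(\cK)$, let $\Phi(x)$ be the weak limit of $\sum_r\mu^{*j}(r)u_r^*xu_r$ along a fixed free ultrafilter on $\mathbb N$. If $E\subset H$ is finite, then $\Pi(ES)\in\mathcal C_S$ has finite trace. By the mean ergodic theorem in $L^2(\mathcal C_S,\Tr)$, the operator $\Phi(\Pi(ES))$ commutes with $\cL_d(R)$. It is a positive contraction of finite trace, so it lies under $z_S$. If $q$ is any of the projections defining $z_S$, then $\Tr(q\Phi(\Pi(ES)))=\Tr(q\Pi(ES))$ tends to $\Tr(q)$ as $E$ increases to $H$. Hence $\Phi(\Pi(ES))$ increases to $z_S$.

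The mean $X\mapsto t(\Phi(\Pi(X)))$ defines a probability measure $\mathbb P$ on the Stone--\v Cech compactification $\Omega$ of $H$. Let $O_S\subset\Omega$ be the union of the closures of the sets $ES$ with $E$ finite. We have just shown that $\mathbb P(O_S)=t(z_S)$. Moreover $O_{S_1}\cap O_{S_2}=O_{S_1\cap S_2}$, because $E_1S_1\cap E_2S_2$ is a finite union of left cosets of $S_1\cap S_2$. Consequently
$$Z_\omega=\{k\in H:\omega\in O_{C_H(k)}\}$$
is a subgroup of $H$ for each $\omega\in\Omega$, and
$$\mathbb P(E\subset Z_\omega)=t(z_{C_H(E)})\quad\text{for every finite set }E\subset H.$$
These numbers determine the law of $Z_\omega$, which is therefore invariant under conjugation by \eqref{invariance}. If $\mathbb P(E\subset Z_\omega)>0$, then $\alpha|_R\prec C_H(E)$, so $\langle E\rangle$ is amenable by Claim \ref{centralizer}. Thus $Z_\omega$ is almost surely amenable, and hence almost surely contained in $R_H$. By hypothesis, $s\in Z_\omega$ with positive probability.
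\end{proof}

We can now show that the gradings by $B$ and by $H/R_H$ commute up to an intertwiner.

\begin{claim}\label{commute}
There is a finite set $E\subset G$ with $\inf_g\|\beta\gamma\alpha(u_g)\|_{EgRE}>0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{commute}]
Put $\Lambda=\{(h,k)\in H\times H:hR_H=kR_H\}$, and view $\cN\ot\cL(H)$ as a twisted group algebra of $H\times H$. The diagonal subgroup meets its conjugate by $(1,s)$ in the diagonal copy of $C_H(s)$. By Lemma \ref{double} and Claim \ref{irs},
\begin{equation}\label{support}
\text{every self-intertwiner of $\Delta\alpha|_R$ is supported on $\Lambda$.}
\end{equation}

Consider the homomorphisms $\Theta=\alpha\delta\beta\Delta\alpha$ and $\Theta_0=\Delta\alpha\otimes1$ from $\cM$ to $\MM(\cN\ot\cL(H)\ot\cL(B))$. Claim \ref{locate}(a) and Lemma \ref{degree}, with $\phi$ trivial, give $\delta\beta\Delta\alpha|_R\sim\beta\Theta_0|_R$. By Lemma \ref{frob}(a), the space $\cV$ of intertwiners of $\Theta|_R$ and $\Theta_0|_R$ is nonzero. As $R$ is normal, $\cV$ is invariant under $T\mapsto\Theta(u_g)T\Theta_0(u_g)^*$ for all $g\in G$. By \eqref{support}, the elements of $\cV^*\cV$ are supported on $\Lambda$. So is $\Theta_0(u_g)$, and hence so is
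$$T^*\Theta(u_g)T'=T^*\big(\Theta(u_g)T'\Theta_0(u_g)^*\big)\Theta_0(u_g)\qquad(T,T'\in\cV).$$

Choose a maximal family of partial isometries $T_i\in\cV$ with orthogonal ranges. Then $q=\sum_iT_iT_i^*$ is the left support of $\cV$, so it commutes with $\Theta(\cM)$. If $q_0$ is a large enough finite partial sum, then for all $g$ the sum over the corresponding indices satisfies
$$\sum_{i,j}\|T_i^*\Theta(u_g)T_j\|_\Lambda^2=\|q_0\Theta(u_g)q_0\|_2^2\geq\tau(q)/2.$$
By \eqref{approx}, $\Theta\prec\Lambda$. Lemma \ref{frob}(c) then gives $\alpha\delta\beta\Delta\prec\Lambda$.

We now evaluate on $H$. Since $\alpha\delta\beta\Delta(v_h)=\alpha\delta\beta(v_h)\otimes\lambda_h$, we obtain
$$\inf_h\|\alpha\delta\beta(v_h)\|_{E_1hR_HE_1}>0$$
for some finite set $E_1\subset H$. By Lemma \ref{degree}, this says that $\gamma\alpha\delta\beta\sim\alpha\delta\beta\gamma$. Lemma \ref{frob}(a) gives $\beta\gamma\alpha\delta\beta\sim\delta\beta\gamma$, and Lemma \ref{frob}(b) gives $\beta\gamma\alpha\delta\sim\delta\beta\gamma\alpha$. Since $\beta\gamma\alpha\delta(u_g)=\beta\gamma\alpha(u_g)\otimes\lambda_{gR}$, the claim follows from Lemma \ref{degree}.
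\end{proof}

\begin{claim}\label{coset}
Let $S\lhd H$. If $\inf_g\|\beta\delta_S\alpha(u_g)\|_{EgRE}>0$ for some finite set $E\subset G$, then $\inf_g\max_{X\in H/S}\|\alpha(u_g)\|_X>0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{coset}]
By Proposition \ref{bernoulli}, there is $\e>0$ such that for each $g$ some $g'\in G$ satisfies
$$\e\leq\|\beta\delta_S\alpha(u_g)\|_{\{g'\}}^2=\sum_{X\in H/S}\|\beta(\alpha(u_g)_X)\|_{\{g'\}}^2.$$
By \eqref{coef} and the right boundedness of the $\zeta_k$, the Fourier coefficient of $\beta(y)_{kl}$ at $g'$ has the form $\langle y,\eta_{kl}\rangle$, where $\eta_{kl}\in\ell^2H$ has norm bounded independently of $g'$. Since $|\langle y_X,\eta_{kl}\rangle|\leq\|y\|_X\|\eta_{kl}\|_X$, the sum above is at most a constant times $\max_X\|\alpha(u_g)\|_X^2$.
\end{proof}

To finish the proof, we apply Claim \ref{coset} twice. With $S=R_H$, Claims \ref{commute} and \ref{coset} give $\e>0$ with the following property. For each $g$ there are $X\in H/R_H$ and indices $i,j$ such that $y=(\alpha(u_g)_{ij})_X$ has $\|y\|_2\geq\e$. For any $h\in X$ we can write $y=v_ha$ with $a$ in the unit ball of $\cL_c(R_H)$. By \eqref{coef},
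$$\e^2\leq\tau(y^*\alpha(u_g)_{ij})=\langle w_i^*u_gw_j\beta(a^*),\beta(v_h)\rangle.$$
Approximate $w_i$ and $w_j$ by finite Fourier sums and use Claim \ref{locate}(b). We find a finite set $E\subset G$, independent of $g$ and $a$, such that the part of $w_i^*u_gw_j\beta(a^*)$ outside $EgRE$ has $2$-norm at most $\e^2/(2\|\beta(1)\|_2)$. Hence $\|\beta(v_h)\|_{EgRE}\geq\e_1$ for all $h\in X$, where $\e_1>0$ does not depend on $g$. Therefore
$$\|\beta\Delta\alpha(u_g)\|_{EgRE}^2=\sum_{h\in H}\|\alpha(u_g)\|_{\{h\}}^2\|\beta(v_h)\|_{EgRE}^2\geq\e^2\e_1^2.$$
Claim \ref{coset} with $S=\{1\}$ now gives the theorem.
\end{proof}

\section{Rigidity for property (T) FC-central extensions}\label{rigidity}

\noindent The last step does not use the wreath-like structure. We keep the notation of Section \ref{bim}.

\begin{thm}\label{height}
Let $G$ be any property (T) group, $H$ any group, and $\cK$ a nonzero bifinite $\cL_d(G)$-$\cL_c(H)$-bimodule. If $\inf_g\max_h\|\alpha(u_g)\|_{\{h\}}>0$, then there is a subgroup $\Sigma\leqslant G\times H$ satisfying \emph{(a)} and \emph{(b)} of Theorem A.
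\end{thm}

\begin{proof}
Let $\rho(g,h)\xi=u_g\xi v_h^*$ and $\pi=\rho\otimes\overline\rho$. Then $\pi$ is a unitary representation of $G\times H$. Its restrictions to $G$ and to $H$ are contained in multiples of the regular representations, so their coefficients vanish at infinity. Call $X\subset G$ \emph{syndetic} if $G=EX$ for a finite set $E$. We will use the following observation twice.

\begin{enumerate}
\item[($*$)] Let $Y\subset G\times H$ be such that $\pr_G(Y)$ is syndetic and some finite sum of absolute values of coefficients of $\pi$ is bounded below on $Y$. If $\pr_H(Y)\subset ES$ with $E$ finite and $S\leqslant H$, then $S$ has finite index.
\end{enumerate}

\noindent Indeed, otherwise $\alpha\not\prec S$ by Lemma \ref{frob}(c). So there are $g_j\in G$ with $\|\alpha(u_{g_j})\|_{E'SE'}\to0$ for all finite sets $E'$. By \eqref{coef} and density, $\sup_{h\in ES}|\langle\pi(g_j,h)\eta,\eta'\rangle|\to0$ for all vectors $\eta,\eta'$. Along a subsequence, all $g_j$ lie in one left translate of $\pr_G(Y)$, which is a contradiction.

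\begin{claim}\label{almost}
There is a unit vector $\eta$ such that the set $U=\{s\in G\times H:\|\pi(s)\eta-\eta\|<1/10\}$ has syndetic projection to $G$.
\end{claim}

\begin{proof}[Proof of Claim \ref{almost}]
Let $\omega$ be a minimal idempotent ultrafilter on $G$. Idempotence means that $\lim_{k\to\omega}f(k)=\lim_{g\to\omega}\lim_{g'\to\omega}f(gg')$ for bounded functions $f$. By minimality, $\{g:g^{-1}X\in\omega\}$ is syndetic for every $X\in\omega$ \cite[Theorem 4.39]{HS}. In particular, $XX^{-1}$ is syndetic.

For a map $\phi\colon G\to H$, let $T_\phi$ be the weak limit of $\pi(g,\phi(g))$ along $\omega$, and put $M=\sup_\phi\|T_\phi\|$. The hypothesis and \eqref{coef} give $M>0$. We show that $M=1$.

Call $\phi$ and $\psi$ equivalent if $\phi(g)\psi(g)^{-1}$ equals a constant $k$ on a set in $\omega$. In that case $T_\phi=\pi(1,k)T_\psi$. Otherwise $\phi(g)\psi(g)^{-1}$ tends to infinity along $\omega$. So, for a vector $\xi$ and pairwise inequivalent maps $\phi_1,\dots,\phi_l$, the vectors $\pi(g,\phi_j(g))^*T_{\phi_j}\xi$ are asymptotically orthogonal. Their inner products with $\xi$ tend to $\|T_{\phi_j}\xi\|^2$, so Bessel's inequality gives $\sum_j\|T_{\phi_j}\xi\|^2\leq\|\xi\|^2$. Thus, for each $\e>0$, only finitely many classes satisfy $\|T_\phi\xi\|\geq\e$.

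Suppose that $T_\phi\xi\neq0$, and put $\phi_g(g')=\phi(gg')$. By idempotence, $T_\phi=\lim_{g\to\omega}\pi(g,1)T_{\phi_g}$. Hence $\|T_{\phi_g}\xi\|\geq\|T_\phi\xi\|/2$ for $\omega$-almost all $g$, and so $\omega$-almost all $\phi_g$ are equivalent to a single map $\psi$. Write $T_{\phi_g}=\pi(1,\psi'(g))T_\psi$. Then $T_\phi=T_{\psi'}T_\psi$. This shows that $M\leq M^2$, so $M=1$.

Consequently there are a map $\phi$, unit vectors $\xi,\eta$ and a set $X\in\omega$ with $\|\pi(g,\phi(g))\xi-\eta\|<1/20$ for all $g\in X$. Then $\pr_G(U)\supset XX^{-1}$.
\end{proof}

The next argument is in the spirit of the structure theory of quasi-homomorphisms \cite{FK}.

\begin{claim}\label{central}
There is a subgroup $\Sigma_1\leqslant G\times H$ such that $Z_1=\Sigma_1\cap H$ is finitely generated and central in $\Sigma_1$, and $\pr_G(U^2\cap\Sigma_1)$ is syndetic.
\end{claim}

\begin{proof}[Proof of Claim \ref{central}]
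The set $U$ is symmetric and contains $1$. On $U^3$ we have $|\langle\pi(s)\eta,\eta\rangle|\geq1/2$, so $U^3$ meets each fiber $\{g\}\times H$ in a finite set. Write $G=E\pr_G(U)$ with $E$ finite. Then $U^2\subset E'U$ for the finite set $E'=U^3\cap(E\times H)$. By induction, every power of $U$ meets each fiber in a finite set.

The group $G_0=\pr_G\langle U\rangle$ equals $(E\cap G_0)\pr_G(U)$, so $G_0=\pr_G(U^l)$ for some $l$. The finite set $D=U^{3l}\cap H$ then satisfies $U^lU^l\subset U^lD$. For $k\in D$, the conjugates of $k$ by elements of $U$ lie in the finite set $U^{3l+2}\cap H$. So $\pr_H(U)$ lies in finitely many left cosets of $C_H(k)$, and ($*$) gives $k\in H^{fc}$.

It follows that the normal closure $Z$ of $D$ in $H$ is finitely generated and that its centralizer $H_1$ has finite index. The set $\Sigma_0=U^lZ$ is a group, and $\Sigma_0\cap H=Z$. Put $\Sigma_1=\Sigma_0\cap(G\times H_1)$. Then $Z_1=Z\cap H_1$ is finitely generated and central in $\Sigma_1$. As $\Sigma_1$ has finite index in $\Sigma_0$, finitely many left translates of $U^2\cap\Sigma_1$ cover $U$.
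\end{proof}

The group $G_1=\pr_G(\Sigma_1)\cong\Sigma_1/Z_1$ has finite index in $G$. Decompose $\pi|_{\Sigma_1}=\int^\oplus\pi_\chi\,d\chi$ over the dual of $Z_1$. We may use Haar measure, since $\pi|_{Z_1}$ is contained in a multiple of the regular representation.

We assert that $\pi_\chi$ has a nonzero finite dimensional subrepresentation for a set of $\chi$ of positive measure. Otherwise the representation $\pi_\chi\otimes\overline{\pi_\chi}$ of $G_1$ has no invariant vectors for almost every $\chi$. Define
$$f(g)=\int|\langle\pi_\chi(s)\eta_\chi,\eta_\chi\rangle|\,d\chi,$$
where $s\in\Sigma_1$ is any lift of $g\in G_1$. Let $\mu$ be a symmetric probability measure on $G_1$ with full support. The mean ergodic theorem and dominated convergence give $\sum_g\mu^{*j}(g)f(g_0g)\to0$ for every $g_0\in G_1$. This is impossible, since $f\geq1/2$ on the syndetic set $\pr_G(U^2\cap\Sigma_1)$.

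Put $\Sigma=[\Sigma_1,\Sigma_1]$. By property (T), $\pr_G(\Sigma)=[G_1,G_1]$ has finite index in $G$. If $\pi_\chi$ has a subrepresentation of dimension $q\geq1$, then taking determinants gives $\chi(k)^q=1$ for all $k\in\Sigma\cap Z_1$. For $k$ of infinite order, $\chi(k)$ is almost never a root of unity. So the finitely generated abelian group $\Sigma\cap H=\Sigma\cap Z_1$ is finite, and $\Sigma$ has property (T).

A property (T) group has only countably many classes of finite dimensional irreducible unitary representations \cite{Wa}. One of them is therefore contained in $\pi_\chi|_\Sigma$ for a set of $\chi$ of positive measure, and hence in $\pi|_\Sigma$. It follows that $\Sigma\cap G$ is finite, and ($*$) shows that $\pr_H(\Sigma)$ has finite index. Finally, $\rho|_\Sigma$ is not weakly mixing, because $\rho\otimes\overline\rho$ is not weakly mixing on $\Sigma$. This gives (b).
\end{proof}

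\begin{proof}[\textbf{Proof of Theorem A}]
Theorems \ref{posheight} and \ref{height} provide $\Sigma$. By Goursat's lemma, $\pr_G(\Sigma)/(\Sigma\cap G)\cong\pr_H(\Sigma)/(\Sigma\cap H)$, so $G\cong_vH$.
\end{proof}

\begin{rem}\label{strict}
In \cite{CFQOT}, the finite subgroups in the definition of $\cong_v$ are required to be normal in $G$ and $H$. The normal closure $F_2$ of $\Sigma\cap H$ in $H$ is generated by a finite conjugation invariant set of torsion elements, so it is finite by Dicman's lemma. Replacing $\Sigma$ by $\Sigma F_2$ preserves (a) and makes $\Sigma\cap H$ normal in $H$. The finite group $\Sigma\cap G$ lies in $G^{fc}$. If $G^{fc}$ is central, as in \cite{CFQOT}, then $\Sigma\cap G$ is normal in $G$. If the nontrivial elements of $G^{fc}$ survive in finite quotients, as in Theorem C, we can make $\Sigma\cap G$ trivial by intersecting $\Sigma$ with $G'\times H$ for a suitable finite index subgroup $G'\leqslant G$. In both cases the stricter conclusion holds.
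\end{rem}

\begin{proof}[\textbf{Proof of Theorem B}]
Let $\cK$ be irreducible, and let $\Sigma$ and the finite dimensional subspace $\cV$ be given by Theorem A. As $G$ and $H$ are ICC, $\Sigma$ is the graph of an isomorphism between finite index subgroups. An element of $G$ or of $H$ which commensurates $\Sigma$ centralizes a finite index subgroup, so it is trivial. The commensurator of $\Sigma$ in $G\times H$ is therefore again such a graph, and it contains $\Sigma$ with finite index. After enlarging $\Sigma$ and $\cV$, we may assume that $\Sigma$ is its own commensurator. Write $\Sigma$ as the graph of $\phi\colon G_0\to H_0$.

Let $q$ be the projection onto $\cV$ and put $f(s)=\|q\rho(s)q\|_{\rm HS}$. The function $f$ is $\Sigma$-bi-invariant and satisfies $f(s^{-1})=f(s)$. It vanishes at infinity on $(G\times H)/\Sigma$, which is a finite union of $H$-orbits. So if $f(s)\ne0$, then $\Sigma s\Sigma$ and $\Sigma s^{-1}\Sigma$ are finite unions of left cosets, and $s\in\Sigma$. The subspaces $\rho(s)\cV$, for $s\in(G\times H)/\Sigma$, are thus orthogonal. By irreducibility, $\cK$ is induced from $\cV$. Its left and right dimensions are
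$$[H:H_0]\dim\cV\quad\text{and}\quad[G:G_0]\dim\cV.$$

The bimodule associated with $\Psi$ is irreducible and has dimensions $t$ and $1/t$. Hence $t=1$, $G_0=G$, $H_0=H$ and $\dim\cV=1$. So there is a unit vector $w\in L^2(\cN)$ with $\Psi(u_g)w=\eta_gwv_{\phi(g)}$ for scalars $\eta_g\in\mathbb T$. Then $ww^*$ commutes with the factor $\cN$, so $w$ is a unitary. For the last assertion, note that $\cL(G)\cong\cL(H)$ forces $H$ to be ICC.
\end{proof}

\subsection{Open problems}
For groups in $\sW$ which are not ICC, Theorem A gives only a virtual isomorphism. The examples $\Z/4\Z\times W$ and $(\Z/2\Z)^2\times W$ show that no more is true in general. We have not determined which of these groups are W$^*$-superrigid; a sufficient condition for central extensions split over the base is given in \cite[Corollary D]{CFQOT}.

Hyperbolicity enters the proof of Theorem A only through Theorem \ref{pv}, in Claim \ref{locate}. The theorem therefore holds whenever $B$ is weakly amenable and bi-exact, which is the generality of \cite[Theorem 1.4]{PV}. We do not know whether any such assumption is needed.

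\begin{ques}
Is every property (T) group in $\WR(A,B\curvearrowright I)$ virtually W$^*$-superrigid when $A$ is nontrivial, $B$ is an arbitrary infinite group, and the action on $I\neq\emptyset$ is free?
\end{ques}

\end{document}
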